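\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{deff}{Definition}[section]
\theoremstyle{plain}
\newtheorem{teo}[deff]{Theorem}
\newtheorem{lem}[deff]{Lemma}
\newtheorem{prop}[deff]{Proposition}
\newtheorem{cor}[deff]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\Df}{\mathfrak{D}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\ks}{\mathsf{k}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
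\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}

\title[Endpoint Sobolev Inequalities]{Besov Spaces on Filtered Lie Groups and Endpoint Sobolev Inequalities: Cancelling Systems, Traces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all left-invariant differential systems $A$ on a filtered Lie group for which the $L^1$ norms of $u$ and $Au$ control the critical Besov norms of $u$: they are those whose principal part is Rockland and cancelling. This yields Sobolev--Lorentz and Hardy inequalities, even for some systems with no compatibility conditions. On graded groups, including $\R^n$, we also find the critical exponent for the related $L^1$ trace inequalities.
\end{abstract}

\maketitle

\section{Introduction}

Sobolev inequalities with an $L^1$ norm on the right-hand side are beyond the reach of Calder\'on--Zygmund theory. If $A$ is a homogeneous elliptic system of order $k$ on $\R^n$, $n\geq 2$, then $\norm{Au}_{1}$ controls $D^{k-1}u$ in weak $L^{n/(n-1)}$. The strong estimate is true for the gradient and false for the Laplacian. Bourgain and Brezis~\cite{BB} discovered that it holds for Hodge systems in most degrees (cf.\ also~\cite{LS}). Van Schaftingen~\cite{VS} then proved that it holds exactly when $A$ is \emph{cancelling}, that is, when its range contains no non-zero Dirac mass. The optimal Lorentz and Besov targets, with second index $1$, were reached by Hernandez and Spector~\cite{HS} for divergence-free fields (in the Lorentz scale), and by Stolyarov~\cite{St1} in general.

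A natural non-commutative framework for this problem is that of filtered Lie groups~\cite{ER}. It includes Riemannian and sub-Riemannian Lie groups, graded groups, and anisotropic Euclidean spaces. Besov and Triebel--Lizorkin spaces on these groups are studied in Calzi's paper~\cite{C} and in the work which it continues. That theory describes the Sobolev spaces $W^{k,p}$ for $p\in(1,\infty)$ and suitable $k$. For $L^1$ data, its embeddings only lead to the spaces $B^{p,\infty}_{k-Q/p'}$, where $Q$ is the local homogeneous dimension.

Strong estimates are known on stratified groups for divergence-free fields~\cite{CVS} and, in the Lorentz scale, for the horizontal gradient~\cite{KPS}. They are also known on Heisenberg groups for the Rumin complex~\cite{BFP} and for the $\overline\partial_b$ complex~\cite{Y,WY}, with some exceptional degrees. The most general result we know of is due to Van Schaftingen and Yung~\cite{VSY}. It gives a sufficient condition on stratified groups, namely the existence of a suitable differential operator $L$ with $LA=0$. A characterization has been missing, and neither Euclidean proof carries over. The one in~\cite{VS} turns cancellation into a differential compatibility condition, which is impossible in general, as we shall see. The one in~\cite{St1} uses a monotonicity formula for Gaussians, and the fact that the heat flow commutes with $A$.

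In this paper we solve the problem on every filtered Lie group. More precisely, we shall:
\begin{itemize}
\item prove that a left-invariant system $A$ of degree $k$ satisfies
\[
\norm{u}_{B^{p,1}_{k-Q/p'}}\leq C_p\big(\norm{Au}_1+\norm{u}_1\big)\qquad\text{for every } p\in(1,\infty]
\]
if and only if its principal part is Rockland and cancelling (Theorem~\ref{teo:main});
\item deduce Sobolev--Lorentz and Hardy inequalities, and characterize the maximally hypoelliptic systems on a stratified group which satisfy the Sobolev inequality of~\cite{VSY} (Corollaries~\ref{cor:lor} and~\ref{cor:strat});
\item show that the Gagliardo--Nirenberg inequality for $\overline\partial_b$ on $\mathbb H^n$ holds also in the degrees $1$ and $n-1$, where its Euclidean analogue fails. In particular, the condition of~\cite{VSY} is not necessary (Proposition~\ref{prop:dbar});
\item prove that the critical exponent for $L^1$ trace inequalities on an invariant space of distributions on a graded group is the least Hausdorff dimension of the positive measures associated with that space (Theorem~\ref{teo:trace}). To our knowledge this is new even on $\R^n$. We do not decide what happens at the critical exponent itself.
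\end{itemize}

The main tool is a Tauberian theorem: for integrable functions, the critical Besov norm may be computed with \emph{any} kernel which is invertible at the identity. We borrow from~\cite{ASW,St1} the idea that at each scale either the $L^1$ norm of the regularized function increases, or the function is almost a positive measure times a fixed vector. Instead of a monotonicity formula, we obtain a contraction with an arbitrarily small factor by crossing many scales at once. Sharp constants are then unnecessary, and iterated averages over balls can replace the heat flow.

Section~\ref{sec:2} contains the preliminaries, and Section~\ref{sec:3} the Tauberian theorem. In Section~\ref{sec:4} we shall prove the characterization, and in Section~\ref{sec:5} we shall apply it. Section~\ref{sec:6} deals with traces.

\section{Preliminaries}\label{sec:2}

\subsection{Filtered Lie Groups}

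We adopt the setting of~\cite[Section 2]{C}. Thus, $G$ is a non-trivial connected Lie group whose Lie algebra has an increasing filtration $(\gf_\lambda)$, with $[\gf_\lambda,\gf_\mu]\subseteq\gf_{\lambda+\mu}$, whose jumps are commensurable and $\geq 1$. Let $G_*$ be the associated graded group, with dilations $z\mapsto r\cdot z$ and homogeneous dimension $Q$. Let $U_m$ be the space of left-invariant differential operators of degree at most $m$. The class of $Y\in U_m$ modulo the operators of degree $<m$ is a left-invariant operator $Y_*$ on $G_*$, homogeneous of degree $m$, called the \emph{principal part} of $Y$. We use the same notation for matrices of operators. The letters $V$ and $E$ denote non-zero finite-dimensional complex Hilbert spaces.

We endow $G$ with a \emph{left} Haar measure $\beta$ and with the left-invariant control distance $d$, and write $\abs{x}=d(e,x)$. Then, $\beta(B(x,r))\asymp r^Q$ for $r\leq1$, and the volume of balls grows at most exponentially. We set $r_j=4^{-j}$ throughout, and $\N=\{0,1,\dots\}$.

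\subsection{Weights and Test Functions}

For $j\in\N$, define
\[
w_j(x,y)=\Big(1+\frac{d(x,y)}{r_j}\Big)^{-Q-1}\ee^{-c\,d(x,y)},\qquad S_jg(x)=\int_G w_j(x,y)g(y)\dd\beta(y).
\]
Then, $w_{j+1}\leq w_j\leq4^{Q+1}w_{j+1}$. We fix $c\geq0$ so large that the first of the following estimates holds; the second one is clear:
\begin{equation}\label{eq:w1}
\int_Gw_j(x,y)\dd\beta(y)\lesssim r_j^Q,\qquad w_j(x',y')\asymp w_j(x,y)\quad\text{if } d(x,x'),\,d(y,y')\leq8r_j.
\end{equation}
In addition,
\begin{equation}\label{eq:w2}
\int_{B(x,4r_j)}w_i(z,y)\dd\beta(z)\lesssim r_i^Qw_j(x,y)\qquad\text{for } i\geq j.
\end{equation}
This follows from~\eqref{eq:w1} if $d(x,y)\leq8r_j$. Otherwise, the integrand is $\lesssim(r_i/r_j)^{Q+1}w_j(x,y)$.

\begin{deff}
We denote with $\Tc_j$ the set of the (scalar or matrix-valued) functions $\phi$ on $G$ such that
\[
\abs{\phi(y)}\leq w_j(e,y),\qquad\abs{\phi(y)-\phi(y')}\leq\frac{d(y,y')}{r_j}\,w_j(e,y)\quad\text{if } d(y,y')\leq r_j.
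\]
We write
\[
\phi[f](x)=\int_G\phi(x^{-1}y)f(y)\dd\beta(y),\qquad\Nc_jf=\sup_{\phi\in\Tc_j}\abs{\phi[f]}.
\]
\end{deff}

By Schur's test, $\norm{\phi[f]}_p\lesssim r_j^Q\norm{f}_p$ for $\phi\in\Tc_j$ and $p\in[1,\infty]$.

\subsection{Transplantation}

Fix an orthonormal basis $(X_i)$ of $\gf$ compatible with the filtration, with degrees $d_i$, and use it to identify $\gf$, $\gf_*$ and $G_*$ as sets. Let $\Omega=\{z\colon\max_i\abs{z_i}^{1/d_i}<\rho_0\}$, with $\rho_0$ small, and set $\theta_j(z)=\exp_G(r_j\cdot z)$ for $z\in r_j^{-1}\cdot\Omega$. Then, $\abs{\exp_Gz}\asymp\max_i\abs{z_i}^{1/d_i}$ on $\Omega$ (cf.~\cite[Proposition 6.1]{ER}).

By the Baker--Campbell--Hausdorff formula, the group law of $G$ and the density of $r_j^{-Q}\beta$, read in the chart $\theta_j$, converge locally uniformly to the group law and to the Haar density of $G_*$. Moreover, the coefficient of $\partial_l$ in $X_i$, in exponential coordinates, contains only monomials of weighted degree $\geq d_l-d_i$, and those of degree $d_l-d_i$ make up $(X_i)_*$. Hence, for every $Y\in U_m$ there is $\eps>0$ such that
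\begin{equation}\label{eq:tr}
r_j^m(Yg)\circ\theta_j=(Y_*+r_j^\eps R_j)(g\circ\theta_j).
\end{equation}
Here, the $R_j$ are differential operators of bounded order whose coefficients have polynomial growth with all their derivatives, uniformly in $j$. The same holds for right-invariant operators.

\begin{deff}
A \emph{bump sequence} is a sequence $(\phi_j)_{j\in\N}$ in $C^\infty_c(\exp_G\Omega)$ such that the $\phi_j\circ\theta_j$ are bounded in the Schwartz space $\Sc(G_*)$. Fix $\chi\in C^\infty_c(\Omega)$ equal to $1$ on $\frac12\cdot\Omega$. The \emph{transplant} of $\phi\in\Sc(G_*)$ is the bump sequence given by $\phi_j(\exp_Gz)=\chi(z)\phi(r_j^{-1}\cdot z)$.
\end{deff}

\begin{lem}\label{lem:bump}
Let $(\phi_j)$ be a bump sequence and take $Y\in U_m$. Then, the following hold:
\begin{enumerate}
\item $\phi_j\in C\Tc_j$, with $C$ independent of $j$;
\item $r_j^mY(\phi_j[f])=\phi'_j[f]$ and $r_j^m\phi_j[Yf]=\phi''_j[f]$ for two bump sequences $(\phi'_j)$ and $(\phi''_j)$;
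\item if $(\phi_j)$ and $(\psi_j)$ are the transplants of $\phi$ and $\psi$, and $\int\phi\,Y_*v=\int\psi\,v$ for every test function $v$ on $G_*$, then $r_j^m\phi_j[Yf]=\psi_j[f]+r_j^\eps\rho_j[f]$ for some $\eps>0$ and some bump sequence $(\rho_j)$.
\end{enumerate}
\end{lem}

\begin{proof}
Assertion (1) follows from~\eqref{eq:tr} and the mean value inequality~\cite[Lemma 7.5]{C}, since $d_i\geq1$. A left-invariant derivative of $\phi_j[f]$ acts on $\phi_j$ as a right-invariant one. The formal transpose of $Y$ belongs to $U_m$, and its principal part is the transpose of $Y_*$. Thus, (2) and (3) follow from~\eqref{eq:tr}, because in (3) one has $\phi_j\circ\theta_j-\phi=O(r_j^M)$ in $\Sc(G_*)$ for every $M$, and likewise for $\psi$.
\end{proof}

\subsection{Besov Spaces}

Fix a weighted subcoercive operator $\Lc$ of degree $\Df$, with heat kernel $h_t$, and set $W^{(l)}_t=(t\Lc)^l\ee^{-t\Lc}$. The norm of $B^{p,q}_\alpha$ is
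\[
\norm{\ee^{-\Lc}v}_p+\big\lVert t^{-\alpha/\Df}\norm{W^{(l)}_tv}_p\big\rVert_{L^q((0,1],\mathrm dt/t)},\qquad l\in\N,\quad l>\alpha/\Df.
\]
We recall the following facts from~\cite[Sections 1 and 2]{C}. Different choices of $\Lc$ and $l$ give equivalent norms. One has $B^{p,q}_\alpha\subseteq L^p$ for $\alpha>0$, and $B^{p_1,q}_{\alpha+Q/p_1}\subseteq B^{p_2,q}_{\alpha+Q/p_2}$ for $p_1\leq p_2$. The Gaussian estimates~\cite[Theorem 2.9]{C} give $\norm{Y\ee^{-t\Lc}}_{p\to p}\lesssim t^{-m/\Df}$ for $Y\in U_m$ and $t\leq1$. Together with the mean value inequality, they also show that $y\mapsto r_j^Qh_t(y^{-1})$ belongs to $C\Tc_j$ for $r_{j+1}^\Df\leq t\leq r_j^\Df$. Taking $l=0$, we get
\begin{equation}\label{eq:BN}
\norm{f}_{B^{p,1}_{-Q/p'}}\lesssim\sum_{j\in\N}r_j^{-Q/p}\norm{\Nc_jf}_p\qquad(p>1).
\end{equation}

\begin{lem}\label{lem:besov}
Take $p,q\in[1,\infty]$, $\alpha\in\R$, and an integer $l>\abs\alpha/\Df$. Then, the following hold:
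\begin{enumerate}
\item every $v\in B^{p,q}_\alpha$ is the sum of smooth functions $v_i$, $i\in\N$, depending only on $v$ and $l$, such that $\norm{Yv_i}_p\leq C_Yr_i^{\alpha-m}c_i$ for $Y\in U_m$, where $\norm{(c_i)}_{\ell^q}\lesssim\norm{v}_{B^{p,q}_\alpha}$;
\item if $\alpha>0$ and $\norm{v_i}_p+r_i^{l\Df}\norm{\Lc^lv_i}_p\leq r_i^\alpha c_i$, then $\norm{\sum_iv_i}_{B^{p,q}_\alpha}\lesssim\norm{(c_i)}_{\ell^q}$;
\item if $(\phi_j)$ is a bump sequence, $Y\in U_m$ and $m>\alpha$, then
\[
\big\lVert\big(r_j^{m-\alpha-Q}\norm{\phi_j[Yv]}_p\big)_j\big\rVert_{\ell^q}\lesssim\norm{v}_{B^{p,q}_\alpha};
\]
\item if $\alpha'<\alpha$ and $\tau>0$, then $\norm{v}_{B^{p,1}_{\alpha'}}\leq\tau\norm{v}_{B^{p,1}_\alpha}+C_\tau\norm{v}_1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By~\cite[Lemma 2.19]{C}, $v=\sum_iv_i$ in the sense of distributions, where
\[
v_0=\sum_{s<2l}\frac1{s!}W^{(s)}_1v,\qquad v_i=\frac1{(2l-1)!}\int_{r_i^\Df}^{r_{i-1}^\Df}W^{(2l)}_tv\,\frac{\mathrm dt}t\quad(i\geq1).
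\]
Since $W^{(2l)}_t=(2t\Lc)^l\ee^{-t\Lc/2}W^{(l)}_{t/2}$, we may take $c_0=\norm{\ee^{-\Lc/2}v}_p$ and $c_i=r_i^{-\alpha}\int_{r_i^\Df}^{r_{i-1}^\Df}\norm{W^{(l)}_{t/2}v}_p\frac{\mathrm dt}t$.

(2) Sum the bounds $\norm{W^{(l)}_tv_i}_p\lesssim\min(1,t/r_i^\Df)^l\,r_i^\alpha c_i$.

(3) Decompose $v$ as in (1). For $i\leq j$, the contribution of $v_i$ to the $j$-th term is $\lesssim(r_j/r_i)^{m-\alpha}c_i$. For $i>j$, we have $v_i=\Lc^lv'_i$ with $\norm{v'_i}_p\lesssim r_i^{\alpha+l\Df}c_i$, so that the contribution is $\lesssim(r_i/r_j)^{\alpha+l\Df}c_i$ by Lemma~\ref{lem:bump}. Now apply Young's inequality.

(4) Split the integral in the norm at a small $t_0$, and use $\norm{W^{(l)}_tv}_p\leq C(t_0)\norm{v}_1$ for $t\in[t_0,1]$.
\end{proof}

\section{A Tauberian Theorem}\label{sec:3}

\begin{teo}\label{teo:taub}
Take $p\in(1,\infty)$ and $K_0>0$. For $j\in\N$, let $\Phi_j\in K_0\Tc_j$ be an $\mathrm{End}(E)$-valued function with $\Phi_j(e)=I$. Then, there is $C>0$ such that, for every $f\in L^1(G;E)$,
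\[
\norm{f}_{B^{p,1}_{-Q/p'}}\leq C\norm{f}_1+C\sum_{j\in\N}r_j^{-Q/p}\norm{\Phi_j[f]}_p.
\]
\end{teo}

In the localized norms of~\cite[Proposition 4.1]{C} the kernels are perturbations of those given by the heat semigroup. Here they need not satisfy any spectral non-degeneracy condition. On the circle, with $p=2$ and kernels with one-sided spectrum, the statement is essentially the form of Hardy's inequality due to Klemes~\cite{Kl}.

We need some preparation. For $g\in L^1(G;E)$ and a bounded function $\psi\geq0$, define the \emph{defect}
\[
D(g;\psi)=\int_G\psi\abs g\dd\beta-\Big\lvert\int_G\psi g\dd\beta\Big\rvert,
\]
and write $D(g;B)$ when $\psi=1_B$. By the triangle inequality, $D(g;\psi)$ is non-negative and increases with $\psi$.

Let $M_jg(x)$ be the mean of $g$ over $B(x,r_j)$. Since $\beta$ is left-invariant, $M_j$ is symmetric and preserves integrals. Fix $f\in L^1(G;E)$ and a large $n\in\N$. Set $f_n=f$ and, for $0\leq j<n$,
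\[
f_j=M_jf_{j+1},\qquad\sigma_j=M_j\abs{f_{j+1}}-\abs{f_j}\geq0.
\]
For $j\leq n$, set also
\[
b_j=S_j\abs{f_j},\qquad s_j=\sum_{l<n}4^{-\abs{l-j}}S_j\sigma_l.
\]
No constant below will depend on $f$ or $n$.

\begin{lem}\label{lem:chain}
For $0\leq j\leq i\leq n$, the following hold with constants depending only on $G$:
\begin{enumerate}
\item $\sum_l\norm{\sigma_l}_1\leq\norm f_1$;
\item $b_j\lesssim S_j\abs{f_i}\lesssim b_j+\sum_{l=j}^{i-1}S_j\sigma_l$;
\item $\Nc_j(f-f_i)\lesssim4^{j-i}b_j+s_j$; in particular, $\Nc_jf\lesssim b_j+s_j$;
\item $D(f_i;B(x,r_{j+1}))\lesssim\sum_{l=j}^{i-1}S_j\sigma_l(x)$ if $j<i$.
\end{enumerate}
\end{lem}

\begin{proof}
Set $M_{j,i}=M_j\cdots M_{i-1}$ and $M_{j,j}=I$. This operator is positive, preserves integrals, and moves mass by less than $4r_j/3$. Hence, $S_jM_{j,i}g\asymp S_jg$ for $g\geq0$, by~\eqref{eq:w1}. By telescoping,
\begin{equation}\label{eq:tel}
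M_{j,i}\abs{f_i}-\abs{f_j}=\sum_{l=j}^{i-1}M_{j,l}\sigma_l.
\end{equation}
Integrating~\eqref{eq:tel} gives (1), and applying $S_j$ gives (2).

Next, $f-f_i=\sum_{l=i}^{n-1}(I-M_l)f_{l+1}$, and $\abs{(I-M_l)\phi}\leq4^{j-l}w_j(e,\cdot)$ for $\phi\in\Tc_j$ and $l\geq j$. Since $M_l$ is symmetric and left-invariant,
\[
\Nc_j(f-f_i)\leq\sum_{l=i}^{n-1}4^{j-l}S_j\abs{f_{l+1}}.
\]
Then, (3) follows from (2) and from $\Nc_jf_j\leq b_j$.

Finally, set $B=B(x,r_{j+1})$. The kernel of $M_{j,i}$ equals $\beta(B(e,r_j))^{-1}$ on $B\times B$, because $r_j/2+r_j/3<r_j$. As $f_j=M_{j,i}f_i$, the monotonicity of the defect shows that the left-hand side of~\eqref{eq:tel} is at least $D(f_i;B)/\beta(B(e,r_j))$ on $B$. Integration over $B$ gives (4).
\end{proof}

The averages $f_j$ need not satisfy the constraints satisfied by $f$, as $G$ need not be abelian. The next lemma makes up for this.

\begin{lem}\label{lem:G}
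Take $\vartheta,K>0$, $N_0\in\N$, and finite sets $\Fc_j\subseteq K\Tc_j$. Define
\[
F_jg=\max_{\phi\in\Fc_j}\abs{\phi[g]},\qquad\Gc_jg(x)=\vartheta S_j\abs g(x)+KD(g;B(x,r_{j-N_0}))+F_jg(x).
\]
If $N>N_0$ and $4^{-N}K\leq\vartheta$, then
\[
\Gc_jf_{j+N}\leq C_0\vartheta b_j+Cs_j+F_jf\qquad\text{for } N\leq j\leq n-N,
\]
where $C_0$ depends only on $G$, and $C$ on $G,\vartheta,K,N$.
\end{lem}

\begin{proof}
Use Lemma~\ref{lem:chain}\,(2) for the first term. For the second one, use (4) with the indices $j-N_0-1$ and $j+N$. For the third one, use $F_jf_{j+N}\leq F_jf+K\Nc_j(f-f_{j+N})$ and (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:taub}]
\textsc{Step I} Take an integer $H\geq1$, to be chosen later, and set
\[
\Psi_j=\frac1H\sum_{i=j+1}^{j+H}\Phi_i,\qquad\psi_j=\frac1H\sum_{i=j+1}^{j+H}1_{B(e,r_i)}.
\]
The norm of $\Phi_i(y)-1_{B(e,r_i)}(y)I$ is at most $K_0\abs y/r_i$ if $\abs y<r_i$, and at most $K_0w_i(e,y)$ otherwise. Summing two geometric series, we get
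\[
\abs{\Psi_j-\psi_jI}\lesssim H^{-1}w_j(e,\cdot).
\]
Furthermore, $1_{B(e,r_{j+H})}\leq\psi_j\leq1_{B(e,r_j)}$, and $w_{j+2H}(e,y)\lesssim4^{-H}w_j(e,y)$ for $\abs y\geq r_{j+H}$. Since $\int\psi_j\abs g\dd\beta\leq\abs{\int\psi_jg\dd\beta}+D(g;B(e,r_j))$, after a left translation we obtain
\begin{equation}\label{eq:AC}
S_{j+2H}\abs g(x)\leq\vartheta S_j\abs g(x)+D(g;B(x,r_j))+\abs{\Psi_j[g](x)}
\end{equation}
for every $g\in L^1(G;E)$ and $x\in G$. Here, $\vartheta=C(G,K_0)/H$.

\textsc{Step II} We have $\Psi_j\in K\Tc_j$ for some $K\geq1$ depending on $H$. Take $N\geq2H$ as in Lemma~\ref{lem:G}, with $N_0=0$ and $\Fc_j=\{\Psi_j\}$. Apply~\eqref{eq:AC} to $g=f_{j+N}$ and use Lemma~\ref{lem:chain}\,(2). For $N\leq j\leq n-N$, this gives $b_{j+2H}\leq C_1\vartheta b_j+C(s_j+F_jf)$, with $C_1$ independent of $H$. Since the minimum of two positive numbers does not exceed their weighted geometric mean,
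\begin{equation}\label{eq:rec}
b_{j+2H}\leq(C_1\vartheta b_j)^{1/p'}b_{j+2H}^{1/p}+C(s_j+F_jf).
\end{equation}
Now, $b_j^{p-1}\lesssim M_j(b_j^{p-1})$ by~\eqref{eq:w1}. Using in turn the symmetry of $M_j$,~\eqref{eq:w2}, and Lemma~\ref{lem:chain}\,(2), we find
\[
\begin{split}
r_{j+2H}^{-Q}\int_Gb_j^{p-1}b_{j+2H}\dd\beta&\lesssim r_{j+2H}^{-Q}\int_Gb_j^{p-1}M_jb_{j+2H}\dd\beta\\
&\lesssim r_j^{-Q}\int_Gb_j^{p-1}S_j\abs{f_{j+2H}}\dd\beta\lesssim r_j^{-Q}\int_G(b_j+4^{2H}s_j)^p\dd\beta,
\end{split}
\]
with constants independent of $H$. Set $\Ec_j=r_j^{-Q/p}\norm{b_j}_p$. Then,~\eqref{eq:rec} gives
\[
\Ec_{j+2H}\leq C_2\vartheta^{1/p'}\Ec_j+C'r_j^{-Q/p}\big(\norm{s_j}_p+\norm{F_jf}_p\big),
\]
where $C_2$ does not depend on $H$. We fix $H$ so that $C_2\vartheta^{1/p'}\leq1/2$.

\textsc{Step III} By Minkowski's inequality, $r_j^{-Q/p}\norm{S_jg}_p\lesssim\norm g_1$. Hence, $\Ec_j\lesssim\norm f_1$ for every $j$, and $\sum_jr_j^{-Q/p}\norm{s_j}_p\lesssim\norm f_1$ by Lemma~\ref{lem:chain}\,(1). Summing the recursion over $j$, we obtain
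\[
\sum_{j\leq n-N}\Ec_j\lesssim\norm f_1+\sum_{j\in\N}r_j^{-Q/p}\norm{\Phi_j[f]}_p.
\]
By Lemma~\ref{lem:chain}\,(3), the same bound holds for $\sum_{j\leq n-N}r_j^{-Q/p}\norm{\Nc_jf}_p$. Let $n\to\infty$ and apply~\eqref{eq:BN}.
\end{proof}

\section{Endpoint Sobolev Inequalities}\label{sec:4}

In this section, $k>0$ and $A\in U_k\otimes\mathrm{Hom}(V,E)$ is a left-invariant system with principal part $A_*$. We denote with $\delta$ the Dirac mass at the identity.

\begin{deff}
We say that $A_*$ is \emph{Rockland} if $\mathrm d\pi(A_*)$ is injective on $V\otimes\mathcal H_\pi^\infty$ for every non-trivial irreducible unitary representation $\pi$ of $G_*$, where $\mathcal H^\infty_\pi$ is the space of smooth vectors. We say that $A_*$ is \emph{cancelling} if, for every non-zero $a\in E$, the equation $A_*v=a\delta$ has no solution $v\in\Sc'(G_*;V)$.
\end{deff}

\begin{teo}\label{teo:main}
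Consider the inequality
\begin{equation}\label{eq:main}
\norm u_{B^{p,q}_{k-Q/p'}}\leq C\big(\norm{Au}_1+\norm u_1\big)\qquad\text{for every } u\in C^\infty_c(G;V).
\end{equation}
The following conditions are equivalent:
\begin{enumerate}
\item[\textnormal{(i)}] $A_*$ is Rockland and cancelling;
\item[\textnormal{(ii)}] \eqref{eq:main} holds for $q=1$ and every $p\in(1,\infty]$;
\item[\textnormal{(iii)}] \eqref{eq:main} holds for some $q\in[1,\infty)$ and some $p>1$ with $Q/p'<1$.
\end{enumerate}
If $A_*$ is Rockland, then the restriction $Q/p'<1$ may be omitted in \textnormal{(iii)}.
\end{teo}

On $\R^n$ with its usual dilations, this is the combination of the results of~\cite{VS} and~\cite{St1}. The sufficiency is proved in a different way, while the necessity of cancellation follows the idea of~\cite{VS}.

We shall use the following theorem of Christ, Geller, G\l owacki and Polin~\cite[Proposition 2.2 and Theorem 6.2]{CGGP}; cf.~\cite[Section 3]{DH} for systems. Let $\Sc_0$ be the space of Schwartz functions on $G_*$ with all moments equal to zero.

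\begin{teo}\label{teo:CGGP}
Assume that $A_*$ is Rockland. Then, there is a $\mathrm{Hom}(E,V)$-valued function $\Gamma=\Gamma_0+P\log\varrho$ on $G_*\setminus\{0\}$ such that
\begin{equation}\label{eq:fund}
\int_{G_*}\Gamma\,A_*v=v(0)\qquad\text{for every } v\in\Sc(G_*;V).
\end{equation}
Here, $\Gamma_0$ is smooth, $P$ is a polynomial (possibly zero), both are homogeneous of degree $k-Q$, and $\varrho$ is a smooth homogeneous norm. In addition, $A_*$ is hypoelliptic, and $\psi*\Gamma$ is a Schwartz function for every $\psi\in\Sc_0$.\footnote{The degrees may be rescaled to integers. In~\cite{CGGP}, identities such as~\eqref{eq:fund} hold modulo polynomials. The polynomial is zero here, because the derivatives of degree $k$ of $\Gamma$ vanish at infinity.}
\end{teo}

\begin{lem}\label{lem:Phi}
A Rockland system $A_*$ is cancelling if and only if there is $\Phi\in\Sc(G_*;\mathrm{End}(E))$ such that $\Phi(0)=I$ and $\int\Phi\,A_*v=0$ for every $v\in\Sc(G_*;V)$.
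\end{lem}

\begin{proof}
If $\Phi$ exists, testing $A_*v=a\delta$ against $\Phi$ gives $a=0$. Conversely, for an $E^*$-valued $\phi\in\Sc_0$, set
\[
\widetilde\phi=\phi-({}^t\!A_*\phi)*\Gamma.
\]
This is a Schwartz function, and it annihilates $A_*\Sc(G_*;V)$ by~\eqref{eq:fund} and left invariance. It suffices to show that the values $\widetilde\phi(0)$ span $E^*$, since the rows of $\Phi$ may then be chosen among the $\widetilde\phi$. Assume that all these values vanish on $a\in E$, and set $v(z)=\Gamma(z^{-1})a$. Then, $a\delta-A_*v$ annihilates $\Sc_0$, so it is a polynomial. It vanishes at infinity, so it is zero. As $A_*$ is cancelling, $a=0$.
\end{proof}

\begin{lem}\label{lem:reg}
Assume that $A_*$ is Rockland, and take $p\in[1,\infty)$ and $\alpha\in(0,k)$. Then, there is $\alpha'\in(0,\alpha)$ such that, for every $u\in C^\infty_c(G;V)$,
\[
\norm u_{B^{p,1}_\alpha}\lesssim\norm{Au}_{B^{p,1}_{\alpha-k}}+\norm u_{B^{p,1}_{\alpha'}}.
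\]
\end{lem}

\begin{proof}
Take $\chi_0\in C^\infty_c(\frac12\cdot\Omega)$ equal to $1$ near $0$. By~\eqref{eq:fund}, $\int\chi_0\Gamma\,A_*v=v(0)-\int\zeta v$ for some $\zeta\in C^\infty_c(\frac12\cdot\Omega)$. Constant functions $v$ show that $\int\zeta=I$. The function
\[
\eta(z)=(\chi_0\Gamma)(z)-4^{Q-k}(\chi_0\Gamma)(4\cdot z)
\]
is smooth, since it is a polynomial near $0$. By homogeneity, $\int\eta\,A_*v=\int\big(4^Q\zeta(4\cdot z)-\zeta(z)\big)v(z)\dd z$. Passing to transplants by means of Lemma~\ref{lem:bump}\,(3), we get on $G$
\[
r_j^{k-Q}\eta_j[Av]=r_{j+1}^{-Q}\zeta_{j+1}[v]-r_j^{-Q}\zeta_j[v]+r_j^{\eps-Q}\rho_j[v].
\]
If all the left-invariant derivatives of $v$ belong to $L^p$, then $r_j^{-Q}\zeta_j[v]\to v$ in $L^p$, and summation gives
\begin{equation}\label{eq:par}
v=\zeta_0[v]+\Pc Av-\Rc v,\qquad\Pc f=\sum_jr_j^{k-Q}\eta_j[f],\quad\Rc v=\sum_jr_j^{\eps-Q}\rho_j[v].
\end{equation}

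Fix $0<\alpha_0<\min(\eps,\alpha)$ and $\alpha<\alpha_1<k$. Lemmas~\ref{lem:bump} and~\ref{lem:besov}\,(2),(3) show that the operators
\[
\Pc\colon B^{p,1}_{\alpha-k}\to B^{p,1}_\alpha,\qquad\Pc A\colon B^{p,1}_{\alpha_1}\to B^{p,1}_{\alpha_1},\qquad\zeta_0[\,\cdot\,]\colon L^p\to B^{p,1}_{\alpha_1},\qquad\Rc\colon L^p\to B^{p,1}_{\alpha_0}
\]
are bounded. By~\eqref{eq:par}, we also have $\norm{\Rc v}_{B^{p,1}_{\alpha_1}}\lesssim\norm v_{B^{p,1}_{\alpha_1}}$. Write $\alpha=(1-\tau)\alpha_0+\tau\alpha_1$, and set $\alpha'=\tau\alpha_1<\alpha$. By H\"older's inequality,
\[
\norm{\Rc v}_{B^{p,1}_\alpha}\lesssim\norm v_p^{1-\tau}\norm v_{B^{p,1}_{\alpha_1}}^\tau.
\]
Apply this to the pieces $u_i$ of $u\in B^{p,1}_{\alpha'}$ given by Lemma~\ref{lem:besov}\,(1). The right-hand side is then $\lesssim r_i^{\alpha'-\tau\alpha_1}c_i=c_i$. Hence, $\norm{\Rc u}_{B^{p,1}_\alpha}\lesssim\norm u_{B^{p,1}_{\alpha'}}$, and~\eqref{eq:par} gives the assertion.
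\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:main}]
Set $\alpha=k-Q/p'$. Clearly, (ii) implies (iii).

\textsc{Step I} We show that (i) implies (ii). By the Sobolev embeddings, we may assume that $p<\infty$ and $\alpha>0$. Let $(\Phi_j)$ be the transplant of the function $\Phi$ of Lemma~\ref{lem:Phi}. By Lemma~\ref{lem:bump}, with $\psi=0$,
\[
r_j^{-Q/p}\norm{\Phi_j[Av]}_p\lesssim r_j^{k-\alpha}\min\big(r_j^{\eps-k}\norm v_p,\ \norm{Av}_p\big).
\]
The number $k-\alpha+(\eps-k)(1-\tau)$ is positive for $\tau=\alpha/k$, hence also for some $\tau\in(0,\alpha/k)$. For this $\tau$,
\[
\sum_jr_j^{-Q/p}\norm{\Phi_j[Av]}_p\lesssim\norm v_p^{1-\tau}\norm{Av}_p^\tau.
\]
Applying this to the pieces of $u\in B^{p,1}_{\tau k}$, we see that $\sum_jr_j^{-Q/p}\norm{\Phi_j[Au]}_p\lesssim\norm u_{B^{p,1}_{\tau k}}$. Theorem~\ref{teo:taub} and Lemma~\ref{lem:reg} now give
\[
\norm u_{B^{p,1}_\alpha}\lesssim\norm{Au}_1+\norm u_{B^{p,1}_{\alpha''}}
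\]
for some $\alpha''<\alpha$. Since $u$ is a test function, the last term may be absorbed by Lemma~\ref{lem:besov}\,(4).

\textsc{Step II} Assume that~\eqref{eq:main} holds for some $p>1$ and $q<\infty$. We transfer it to $G_*$. Take $\phi\in C^\infty_c(\frac12\cdot\Omega)$ and $Y\in U_m$ with $m\geq k$, and set $\phi^{(j)}(z)=\phi(r_j^{-1}\cdot z)$. We claim that, on $G_*$,
\begin{equation}\label{eq:model}
\big\lVert\big(r_j^{m-\alpha-Q}\norm{\phi^{(j)}[Y_*v]}_p\big)_{j\in\N}\big\rVert_{\ell^q}\lesssim\norm{A_*v}_1\qquad\text{for } v\in C^\infty_c(G_*;V).
\end{equation}
Indeed, set $u^{(n)}=r_n^{k-Q}v\circ\theta_n^{-1}$ for large $n$. By~\eqref{eq:tr}, $\norm{Au^{(n)}}_1\to\norm{A_*v}_1$ and $\norm{u^{(n)}}_1\to0$. Moreover, $r_n^{m-k}\phi_{n+j}[Yu^{(n)}]\circ\theta_n$ converges to $\phi^{(j)}[Y_*v]$ locally uniformly, for every $j$. Apply Lemma~\ref{lem:besov}\,(3) and~\eqref{eq:main} to $u^{(n)}$. The powers of $r_n$ cancel because $k-\alpha=Q/p'$, and Fatou's lemma gives~\eqref{eq:model}.

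\textsc{Step III} Assume also that $Q/p'<1$. We show that $A_*$ is Rockland. Suppose that $\mathrm d\pi(A_*)\xi=0$, where $\pi$ is non-trivial and irreducible and $0\neq\xi\in V\otimes\mathcal H^\infty_\pi$. Let $Y_*$ be a power of a scalar Rockland operator, of degree $m\geq k$. Choose $\phi$ close to $\delta$, so that $\pi(\phi)\,\mathrm d\pi(Y_*)\xi$ has a non-zero component $\xi'\in\mathcal H^\infty_\pi$. Let $B_R$ be the ball of radius $R$ about $0$ for a homogeneous left-invariant distance on $G_*$ (cf.~\cite{HeS}). Define
\[
c_{\xi_1}(z)=\langle\pi(z)\xi_1,\xi'\rangle,\qquad J(R)=\int_{B_R}\abs{c_{\xi'}}.
\]
The function $J$ is positive, increasing, and $O(R^Q)$.

By~\cite{Ho}, every $\xi_1\in\mathcal H^\infty_\pi$ equals $\pi(\psi)\xi'$ for some $\psi\in\Sc(G_*)$. Then, $c_{\xi_1}(z)=\int\psi(y)c_{\xi'}(zy)\dd y$, whence $\int_{B_R}\abs{c_{\xi_1}}\leq C_{\xi_1}J(2R)$ for $R\geq1$.

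Take $\chi_1\in C^\infty_c(B_3)$ equal to $1$ on $B_2$, and set $v(z)=\chi_1(R^{-1}\cdot z)c_\xi(z)$, where $c_\xi$ is defined componentwise. Since $A_*c_\xi=0$, the Leibniz rule gives $\norm{A_*v}_1\lesssim R^{-1}J(6R)$. For large $R$, a component of $\phi[Y_*v]$ equals $c_{\xi'}$ on $B_R$. By H\"older's inequality and the term $j=0$ in~\eqref{eq:model},
\[
J(R)\lesssim R^{Q/p'-1}J(6R).
\]
Thus, $J(6R)/J(R)\to\infty$, which contradicts the polynomial growth of $J$.

\textsc{Step IV} Finally, assume that $A_*$ is Rockland and that~\eqref{eq:model} holds. Suppose that $A_*v_0=a\delta$. By hypoellipticity, $v_0$ is smooth off $0$. A cut-off therefore gives a compactly supported distribution $v$ with $A_*v=a\delta+g$, where $g\in C^\infty_c(G_*;E)$. Convolution on the left commutes with $A_*$. Applying~\eqref{eq:model}, with $Y=A$ and $\phi\neq0$, to left mollifications of $v$, we infer that the sequence $r_j^{-Q/p}\norm{\phi^{(j)}[a\delta+g]}_p$ belongs to $\ell^q$. Since $p>1$, this sequence converges to $\abs a\,\norm\phi_p$. Hence, $a=0$.
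\end{proof}

\section{Applications}\label{sec:5}

We call $G$ \emph{graded} if $G=G_*$, with the filtration induced by the gradation.

\begin{cor}\label{cor:lor}
Assume that $A_*$ is Rockland and cancelling. Take $Y\in U_m$ with $0<k-m<Q$, and define $p$ by $Q/p'=k-m$. Then, for every $u\in C^\infty_c(G;V)$,
\[
\norm{Yu}_{L^{p,1}}+\int_{B(e,1)}\frac{\abs{Yu(x)}}{\abs x^{k-m}}\dd\beta(x)\lesssim\norm{Au}_1+\norm u_1.
\]
If $G$ is graded and $A$ and $Y$ are homogeneous of degrees $k$ and $m$, then $\norm u_1$ may be omitted and $B(e,1)$ may be replaced with $G$.
\end{cor}

\begin{proof}
Fix $p_0\in(1,p)$. By Theorem~\ref{teo:main} and Lemma~\ref{lem:besov}\,(1), $u=\sum_iu_i$, where
\[
\norm{Yu_i}_{p_0}\leq r_i^{Q/p_0-Q/p}c_i,\qquad\norm{Yu_i}_\infty\leq r_i^{-Q/p}c_i,\qquad\sum_ic_i\lesssim\norm{Au}_1+\norm u_1.
\]
Hence, $\norm{Yu_i}_{L^{p,1}}\lesssim\norm{Yu_i}_{p_0}^{p_0/p}\norm{Yu_i}_\infty^{1-p_0/p}\leq c_i$. The Hardy inequality follows, because $\abs{\,\cdot\,}^{m-k}1_{B(e,1)}\in L^{p',\infty}$. The last assertion follows by dilation.
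\end{proof}

\begin{cor}\label{cor:strat}
Let $G$ be stratified, with $Q\geq2$ and horizontal gradient $\nabla_b$, and let $A$ be a homogeneous Rockland system of order $k$. Then, the inequality
\[
\norm{\nabla_b^{k-1}u}_{Q/(Q-1)}\lesssim\norm{Au}_1,\qquad u\in C^\infty_c(G;V),
\]
holds if and only if $A$ is cancelling.
\end{cor}

In particular, whenever this inequality holds, so do its Besov and Lorentz refinements.

\begin{proof}
Sufficiency follows from Corollary~\ref{cor:lor}. Conversely, take $v$, with $Av=a\delta+g$, as in \textsc{Step IV} above. By mollification, $\nabla_b^{k-1}v\in L^{Q/(Q-1)}$. Hence, $a\delta+g$ is a sum of horizontal derivatives of functions $g_i\in L^{Q/(Q-1)}$. Test against $\phi(r^{-1}\cdot z)$, where $\phi\in C^\infty_c(B_1)$ and $\phi(0)=1$. The $L^Q$ norm of its horizontal gradient does not depend on $r$, so that $\abs a\lesssim\sum_i\norm{g_i}_{L^{Q/(Q-1)}(B_r)}+r^Q$. Letting $r\to0$, we get $a=0$.
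\end{proof}

We now consider the `Goodman' space $W^{k,1}$ of the $u$ such that $Yu\in L^1$ for every $Y\in U_k$. Let $(Y_i)$ be a minimal basis of $\gf$, that is, a family whose principal parts induce a basis of $\gf_*/[\gf_*,\gf_*]$. Let $\mathsf d$ be the least common multiple of the $\deg Y_i$.

\begin{prop}
Take $k>0$. Then, $W^{k,1}\subseteq B^{p,1}_{k-Q/p'}$ continuously for every $p\in(1,\infty]$ if and only if $k\in\mathsf d\N$ and $\dim G\geq2$. In this case, for every $u\in C^\infty_c(G)$,
\[
\norm u_{B^{p,1}_{k-Q/p'}}\lesssim\norm u_1+\sum_i\norm{Y_i^{k/\deg Y_i}u}_1.
\]
\end{prop}

For abelian groups, embeddings of this kind are due to Kolyada~\cite{Ko}.

\begin{proof}
Let $A$ list a basis of $U_k$. If $k$ is not an integer multiple of $\deg Y_i$, then $A_*$ vanishes in every character of $G_*$ which is non-trivial only on the $i$-th generator, so it is not Rockland. If $\dim G=1$, then $A_*$ is either zero or not cancelling. This proves the necessity.

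Conversely, set $A=(Y_i^{k/\deg Y_i})_i$. A smooth vector annihilated by powers of the generators of $\gf_*$ is annihilated by the generators, so $A_*$ is Rockland. Since $\dim G\geq2$, there are at least two generators, and the components of $A_*$ are linearly independent. If $A_*v=a\delta$ with $a\neq0$, there are therefore non-zero linear combinations $A',A''$ of these components with $A'v=0$ and $A''v=\delta$. The enveloping algebra of $\gf_*$ is an Ore domain, so $Z'A'=Z''A''$ for some non-zero $Z',Z''$. Then $Z''\delta=0$, which is absurd. Hence, Theorem~\ref{teo:main} applies. The inclusion follows from the density of $C^\infty_c(G)$ in $W^{k,1}$ (cf.~\cite[Proposition 2.28]{C}).
\end{proof}

\begin{prop}\label{prop:dbar}
Take $n\geq2$ and $1\leq q\leq n-1$, and set $Q=2n+2$. Then, for every smooth compactly supported $(0,q)$-form $u$ on the Heisenberg group $\mathbb H^n$,
\[
\norm u_{L^{Q/(Q-1),1}}\lesssim\norm{\overline\partial_bu}_1+\norm{\overline\partial{}_b^*u}_1.
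\]
For $n=2$, the operator $A=(\overline\partial_b,\overline\partial{}_b^*)$ is a $2\times2$ system, and no non-zero left-invariant differential operator $L$ satisfies $LA=0$.
\end{prop}

For $2\leq q\leq n-2$, the inequality with the Lebesgue norm is due to Yung~\cite{Y}. Notice that no square elliptic system on a Euclidean space is cancelling.

\begin{proof}
The Kohn Laplacian $A^*A$ is hypoelliptic in these degrees~\cite{FS}, hence Rockland. So $A$ is Rockland. Let $\overline Z_i=\partial_{\overline z_i}-\mathrm iz_i\partial_t$, take $\psi\in C^\infty_c((0,\infty))$ with integral $1$, and set
\[
F(z,t)=\int_0^\infty\psi(\lambda)\ee^{\mathrm i\lambda t-\lambda\abs z^2}\dd\lambda.
\]
Then, $F$ is a Schwartz function, $F(0)=1$, and $\overline Z_iF=0$ for every $i$. The components of $\overline\partial_bv$ have the form $\sum_i\overline Z_iv_i$, so they annihilate $F$. Similarly, those of $\overline\partial{}_b^*v$ annihilate $\overline F$. Hence, $A$ is cancelling, and Corollary~\ref{cor:lor} applies.

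For $n=2$, the matrix $A^*A$ is diagonal with non-zero entries. The square matrix $A$ is therefore invertible over the skew field of fractions of the enveloping algebra, so that $LA=0$ forces $L=0$.
\end{proof}

\section{Invariant Subspaces and Traces}\label{sec:6}

In this section $G$ is graded, $\Lc$ is a positive Rockland operator, $d$ is a \emph{homogeneous} left-invariant distance, and $c=0$ in the definition of $w_j$. Then~\eqref{eq:w1},~\eqref{eq:w2} and~\eqref{eq:BN} still hold, and so does Section~\ref{sec:3}. We fix a weakly closed subspace $\Wc$ of the space of $E$-valued tempered distributions, invariant under left translations and dilations. We denote with $\Wc^\perp$ its annihilator in the Schwartz space.

\begin{cor}
Take $p\in(1,\infty)$. If $\Wc$ contains no distribution $a\delta$ with $a\neq0$, then
\[
\int_0^\infty t^{Q/(p'\Df)}\norm{\ee^{-t\Lc}f}_p\,\frac{\mathrm dt}t\lesssim\norm f_1\qquad\text{for every } f\in\Wc\cap L^1(G;E).
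\]
\end{cor}

This extends the Besov inequality of~\cite{St1} to graded groups.

\begin{proof}
By the Hahn--Banach theorem, there is a matrix $\Phi$ with rows in $\Wc^\perp$ and $\Phi(e)=I$. Theorem~\ref{teo:taub}, with $\Phi_j(x)=\Phi(r_j^{-1}\cdot x)$, bounds the integral over $(0,1]$. The rest follows by dilation.
\end{proof}

\begin{deff}
We denote with $\Wc_+$ the set of the positive measures $\mu$ such that $S_0\mu(e)<\infty$ and $a\mu\in\Wc$ for some unit vector $a\in E$. We define $\kappa(\Wc)$ as the infimum of the Hausdorff dimensions, with respect to $d$, of the Borel sets charged by some $\mu\in\Wc_+$. If $\Wc_+=\{0\}$, we set $\kappa(\Wc)=Q$.

Take $\gamma\in(0,Q)$. A \emph{$\gamma$-measure} is a positive measure $\nu$ with $\nu(B(x,r))\leq r^\gamma$ for all $x$ and $r$. A \emph{$\gamma$-kernel} is a function $\ks$ on $G\setminus\{e\}$ such that $\abs{\ks(x)}\leq\abs x^{-\gamma}$, and $\abs{\ks(x)-\ks(y)}\leq d(x,y)\abs x^{-\gamma-1}$ for $d(x,y)\leq\abs x/2$.
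\end{deff}

For example, the kernel of the Riesz potential of order $Q-\gamma$ is a multiple of a $\gamma$-kernel.

\begin{teo}\label{teo:trace}
Take $\gamma\in(0,Q)$. Then, the following hold:
\begin{enumerate}
\item[\textnormal{(i)}] if $\gamma<\kappa(\Wc)$, then there is $C>0$ such that
\begin{equation}\label{eq:trace}
\int_G\abs{\ks[f]}\dd\nu\leq C\int_G\frac{\abs{f(x)}}{(1+\abs x)^{Q+1}}\dd\beta(x)
\end{equation}
for every continuous $f\in\Wc$ and for all $\gamma$-kernels $\ks$ and $\gamma$-measures $\nu$ supported in $\overline B(e,1)$. In addition, $\norm{\ks[f]}_{L^1(\nu)}\lesssim\norm f_1$ for integrable $f$, with no restriction on the supports;
\item[\textnormal{(ii)}] if $\gamma>\kappa(\Wc)$, then~\eqref{eq:trace} fails.
\end{enumerate}
\end{teo}

Observe that $\kappa(\Wc)>0$ exactly when $\Wc$ contains no non-zero $a\delta$. Indeed, in that case~\eqref{eq:AC}, whose proof applies to the measure $a\mu$, gives $S_{j+2H}\mu\leq\frac12S_j\mu$ for $\mu\in\Wc_+$ and large $H$. For closed $h$-forms on $\R^n$ one has $\kappa=n-h$: if $a\mu$ is closed, then $\mathrm d\mu\wedge a=0$, so $\mu$ is invariant in at least $n-h$ directions, and planes give equality. For divergence-free fields, where $\kappa=1$, one recovers the trace inequality of~\cite{RSS}. Martingale analogues appear in~\cite{ASW}, and lower bounds for the dimension of the measures in $\Wc$ appear in~\cite{St2}.

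We first make the hypothesis uniform, by a blow-up argument in the spirit of Furstenberg's micro-measures~\cite{Fu}. Fix $\gamma_1\in(0,\kappa(\Wc))$. An \emph{$H$-set} will be a union of at most $4^{H\gamma_1}$ closed balls of radius $3r_H$ with centres in $\overline B(e,1)$.

\begin{lem}\label{lem:unif}
For every $\vartheta>0$ and every sufficiently large $H\in\N$, there are $K>0$, $N_0\in\N$ and a finite set $\Fc\subseteq\Wc^\perp\cap K\Tc_0$ such that
\[
\int_Z\abs g\dd\beta\leq\vartheta S_0\abs g(e)+KD(g;B(e,r_{-N_0}))+\max_{\phi\in\Fc}\abs{\phi[g](e)}
\]
for every $g\in L^1(G;E)$ and every $H$-set $Z$.
\end{lem}

\begin{proof}
We shall use the fact that a sequence of measures $\mu_n$ with $S_0\abs{\mu_n}(e)\leq1$ has a subsequence which converges both vaguely and as tempered distributions. Fix $\gamma_2\in(\gamma_1,\kappa(\Wc))$.

\textsc{Step I} Given $\mu\in\Wc_+$, call $x$ \emph{$(j,L)$-heavy} if $S_{j+i}\mu(x)\geq4^{-i\gamma_2}S_j\mu(x)$ for $i=1,\dots,L$. Let $\eps_L$ be the supremum, over the $\mu\in\Wc_+$ with $S_0\mu(e)=1$, of the $\mu$-measure of the set of $(0,L)$-heavy points in $\overline B(e,1)$. We claim that $\eps_L\to0$.

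Otherwise, there are such measures $\mu_L$ whose restrictions $\mu'_L$ to these sets have masses bounded below. Along a subsequence, $\mu_L\to\mu\in\Wc_+$ and $\mu'_L\to\mu'$, with $0\neq\mu'\leq\mu$. Every $x$ in the support of $\mu'$ is a limit of heavy points $x_L$, and $S_i\mu_L(x_L)\gtrsim4^{-i\gamma_2}$ for $i\leq L$. The complement of $B(e,3)$ contributes $O(4^{-i(Q+1)})$ to this integral. Hence, $S_i\mu(x)\gtrsim4^{-i\gamma_2}$ for large $i$, and this forces $\limsup_{r\to0}r^{-\gamma_2}\mu(B(x,r))>0$. By the Vitali covering lemma, the support of $\mu'$ has dimension at most $\gamma_2$. Since $\mu$ charges it, this contradicts $\gamma_2<\kappa(\Wc)$.

\textsc{Step II} We show that $\mu(Z)\leq\frac\vartheta2S_0\mu(e)$ for every $\mu\in\Wc_+$ and every $H$-set $Z$, if $H$ is large. Assume that $S_0\mu(e)=1$. By invariance, the $(j,L)$-heavy points of $B(y,r_j)$ have measure at most $\eps_LS_j\mu(y)$. Integrating over $y\in B(e,4)$ and using~\eqref{eq:w2}, we see that the $(j,L)$-heavy points of $B(e,3)$ have measure $\lesssim\eps_L$, for every $j\in\N$.

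Fix $\lambda>0$ with $\gamma_2(1-2\lambda)>\gamma_1$. By Chebyshev's inequality, outside a set of $\mu$-measure $\lesssim\eps_L/\lambda$, a point $x\in B(e,3)$ is $(j,L)$-heavy for at most $\lambda H$ indices $j<H$. For such an $x$, move from $j=0$ until $j>H-L$ as follows. At a heavy index, advance by $1$ and use $S_{j+1}\mu\leq S_j\mu$. At any other index, advance by some $i\leq L$ and gain the factor $4^{-i\gamma_2}$. If $H\geq L/\lambda$, this gives $S_H\mu(x)\lesssim4^{-\gamma_2(1-2\lambda)H}$. The same bound then holds for the measure of each ball of $Z$ which contains such an $x$. Therefore,
\[
\mu(Z)\lesssim\eps_L/\lambda+4^{(\gamma_1-\gamma_2(1-2\lambda))H}.
\]
It suffices to choose $L$, and then $H$, large enough.

\textsc{Step III} Fix such an $H$ and a dense sequence $(\phi_i)$ in $\Wc^\perp$. If the lemma fails, then there are functions $g_n$ and $H$-sets $Z_n$ such that $S_0\abs{g_n}(e)=1$, $\int_{Z_n}\abs{g_n}\dd\beta>\vartheta$, and
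\[
D(g_n;B(e,4^n))\to0,\qquad\int_G\phi_ig_n\dd\beta\to0\quad\text{for every } i.
\]
Let $a_n$ be a unit vector in the direction of $\int_{B(e,4^n)}g_n\dd\beta$. Then,
\[
\int_{B(e,4^n)}\Big\lvert\frac{g_n}{\abs{g_n}}-a_n\Big\rvert^2\abs{g_n}\dd\beta=2D(g_n;B(e,4^n))\to0.
\]
Along a subsequence, $a_n\to a$, $\abs{g_n}\beta\to\mu$, and the centres of the balls of $Z_n$ converge to those of an $H$-set $Z$. Hence, $g_n\beta\to a\mu$, so that $a\mu$ annihilates $\Wc^\perp$ and $\mu\in\Wc_+$. Since $S_0\mu(e)\leq1$ and $\mu(Z)\geq\vartheta$, this contradicts \textsc{Step II}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:trace}]
\textsc{Step I} Assume that $\gamma<\kappa(\Wc)$, and fix $\eps>0$ so that $\gamma_1=\gamma+2\eps<\kappa(\Wc)$. Take $\vartheta$, $H$, and $\tau\in(0,1/(2Q+2)]$, to be chosen later. Take $K,N_0,\Fc$ as in Lemma~\ref{lem:unif}, and let $\Fc_j$ consist of the functions $x\mapsto\phi(r_j^{-1}\cdot x)$, $\phi\in\Fc$. Take $N\geq H$ as in Lemma~\ref{lem:G}. We use the notation of Section~\ref{sec:3} for an arbitrary $f\in L^1(G;E)$.

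Let $\nu\neq0$ be a $\gamma$-measure, and set
\[
\omega_j=r_j^{-\gamma}S_j\nu\lesssim1,\qquad\Ec_j=\int_G\abs{f_j}\,\omega_j^\tau\dd\beta.
\]
Since $\omega_j(x)\leq(1+d(x,y)/r_j)^{Q+1}\omega_j(y)$ and $\tau(Q+1)\leq1/2$, we have
\begin{equation}\label{eq:om}
r_j^{-Q}\int_Gb_j\,\omega_j^\tau\dd\beta\lesssim\Ec_j.
\end{equation}

Fix $x\in G$ and $N\leq j\leq n-N$. Let $Z_x$ be the set of the $y\in B(x,r_j)$ such that $\omega_{j+H}(y)>4^{-H\eps}\omega_j(x)$, and let $(y_i)$ be a maximal $r_{j+H}$-separated family in $Z_x$. By~\eqref{eq:w1} and~\eqref{eq:w2}, $\sum_iS_{j+H}\nu(y_i)\lesssim S_j\nu(x)$. Each term exceeds $4^{-H(\gamma+\eps)}S_j\nu(x)$, so there are at most $4^{H\gamma_1}$ points $y_i$ if $H$ is large.

The integral of $\abs{f_{j+H}}$ over $Z_x$ is at most that of $\abs{f_{j+N}}$ over $\bigcup_i\overline B(y_i,3r_{j+H})$. By Lemma~\ref{lem:unif}, translated and dilated, and by Lemma~\ref{lem:G},
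\[
\int_{Z_x}\abs{f_{j+H}}\dd\beta\leq\Gc_jf_{j+N}(x)\leq(C_0\vartheta b_j+Cs_j+F_jf)(x).
\]
On $Z_x$ we use the trivial bound $\omega_{j+H}\lesssim4^{H\gamma}\omega_j(x)$. On the rest of $B(x,r_j)$ we use the definition of $Z_x$ and Lemma~\ref{lem:chain}\,(2). Setting $\Lambda=4^{H\tau}$, we obtain
\[
\int_{B(x,r_j)}\abs{f_{j+H}}\,\omega_{j+H}^\tau\dd\beta\lesssim(\Lambda^{-\eps}+\Lambda^\gamma\vartheta)\,b_j(x)\omega_j(x)^\tau+C(s_j+F_jf)(x).
\]
Integrate in $x$ and use~\eqref{eq:om}. This gives
\[
\Ec_{j+H}\leq C_3(\Lambda^{-\eps}+\Lambda^\gamma\vartheta)\Ec_j+C'r_j^{-Q}\big(\norm{s_j}_1+\norm{F_jf}_1\big),
\]
where $C_3$ depends only on $G$ and $\gamma$. Choose first $\Lambda$ and then $\vartheta$ so that the coefficient of $\Ec_j$ is at most $1/2$. Then choose $H$ so large that the above requirements are met with $\tau=H^{-1}\log_4\Lambda$.

As in the proof of Theorem~\ref{teo:taub}, the recursion bounds $\sum_{j\leq n-N}\Ec_j$. By Lemma~\ref{lem:chain}\,(3) and $\omega_j\lesssim1$,
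\[
r_j^{-\gamma}\int_G\Nc_jf\dd\nu\lesssim\Ec_j+\sum_l4^{-\abs{l-j}}\norm{\sigma_l}_1.
\]
Letting $n\to\infty$, we conclude that
\begin{equation}\label{eq:trN}
\sum_{j\in\N}r_j^{-\gamma}\int_G\Nc_jf\dd\nu\lesssim\norm f_1+\sum_{j\in\N}r_j^{-Q}\norm{F_jf}_1.
\end{equation}

\textsc{Step II} Take $f,\ks,\nu$ as in (i), with $S_0\abs f(e)<\infty$. Let $\chi_1$ be a Lipschitz function equal to $1$ on $\overline B(e,2)$ and supported in $B(e,3)$. Then, $\ks[f]=\ks[\chi_1f]$ on the support of $\nu$. A Lipschitz partition of unity into annuli gives $\ks=\sum_{j\in\N}r_j^{-\gamma}\ks_j$ with $\ks_j\in C\Tc_j$. Since $f\in\Wc$, for $\phi\in\Fc_j$ we have
\[
\phi[\chi_1f](x)=\int_G\phi(x^{-1}y)\big(\chi_1(y)-\chi_1(x)\big)f(y)\dd\beta(y).
\]
The elements of $\Fc$ decay rapidly, so $r_j^{-Q}\norm{F_j(\chi_1f)}_1\lesssim r_jS_0\abs f(e)$. Thus,~\eqref{eq:trN} for $\chi_1f$ yields~\eqref{eq:trace}.

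For general supports, apply a dilate of~\eqref{eq:trace} to the kernel $\ks(x)(1-\abs x/R)_+$ and to the restriction of $\nu$ to $B(e,R)$. Then let $R\to\infty$ and use Fatou's lemma. This proves (i).

\textsc{Step III} Assume that $\gamma>\kappa(\Wc)$. After a translation, some $\mu\in\Wc_+$ has a non-zero restriction $\mu'$ to a compact subset of $B(e,1/4)$ of dimension $<\gamma$. Then, $\sup_jr_j^{-\gamma}\mu'(B(x,r_j))=\infty$ for $\mu'$-almost every $x$. For large $\lambda$, let $\rho(x)$ be the largest $r_j$ such that $\mu'(B(x,r_j))>\lambda r_j^\gamma$. Then, $\mu'(B(x,r))\lesssim\lambda r^\gamma$ for $r\geq\rho(x)$.

By the Vitali covering lemma, there are finitely many disjoint balls $B^i=B(x_i,\rho(x_i))$ with $\sum_i\rho(x_i)^\gamma\asymp1/\lambda$. Set
\[
\nu_\lambda=\sum_i\rho(x_i)^{\gamma-Q}1_{B^i}\,\beta.
\]
The $B^i$ of radius $\geq r$ contribute $\lesssim r^\gamma$ to $\nu_\lambda(B(x,r))$, by disjointness. The smaller ones which meet $B(x,r)$ lie in the ball of radius $5r$ about the centre of any one of them. Since $\nu_\lambda(B^i)\lesssim\mu'(B^i)/\lambda$, they also contribute $\lesssim r^\gamma$. Hence,
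\[
\nu_\lambda(B(x,r))\lesssim\min(r^\gamma,\ \lambda^{-1},\ C_\lambda r^Q).
\]
As $0<\gamma<Q$, a multiple $\nu$ of $\sum_n\nu_{\lambda_n}$ is a $\gamma$-measure supported in $\overline B(e,1)$, provided that $\lambda_n\to\infty$ fast enough.

Let $\ks(x)$ be a small positive multiple of $\abs x^{-\gamma}(1-\abs x)_+$. Then, $\ks[\mu]\gtrsim\lambda$ on each $B^i$, so that $\int\ks[\mu]\dd\nu_\lambda\gtrsim1$ and $\int\ks[\mu]\dd\nu=\infty$. The left mollifications of $a\mu$ by positive test functions are continuous elements of $\Wc$ for which the right-hand side of~\eqref{eq:trace} stays bounded. By Fatou's lemma, the left-hand side tends to $\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ASW} R. Ayoush, D. Stolyarov, M. Wojciechowski, \emph{Sobolev martingales}, Rev. Mat. Iberoam. 37 (2021).

\bibitem{BFP} A. Baldi, B. Franchi, P. Pansu, \emph{Gagliardo--Nirenberg inequalities for differential forms in Heisenberg groups}, Math. Ann. 365 (2016).

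\bibitem{BB} J. Bourgain, H. Brezis, \emph{New estimates for elliptic equations and Hodge type systems}, J. Eur. Math. Soc. 9 (2007).

\bibitem{C} M. Calzi, \emph{Besov and Triebel--Lizorkin spaces on filtered Lie groups, II: pointwise multiplication, localization, differences}, arXiv:2609.16902.

\bibitem{CVS} S. Chanillo, J. Van Schaftingen, \emph{Subelliptic Bourgain--Brezis estimates on groups}, Math. Res. Lett. 16 (2009).

\bibitem{CGGP} M. Christ, D. Geller, P. G\l owacki, L. Polin, \emph{Pseudodifferential operators on groups with dilations}, Duke Math. J. 68 (1992).

\bibitem{DH} S. Dave, S. Haller, \emph{Graded hypoellipticity of BGG sequences}, Ann. Global Anal. Geom. 62 (2022).

\bibitem{ER} A. F. M. ter Elst, D. W. Robinson, \emph{Weighted subcoercive operators on Lie groups}, J. Funct. Anal. 157 (1998).

\bibitem{FS} G. B. Folland, E. M. Stein, \emph{Estimates for the $\overline\partial_b$ complex and analysis on the Heisenberg group}, Comm. Pure Appl. Math. 27 (1974).

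\bibitem{Fu} H. Furstenberg, \emph{Ergodic fractal measures and dimension conservation}, Ergodic Theory Dynam. Systems 28 (2008).

\bibitem{HeS} W. Hebisch, A. Sikora, \emph{A smooth subadditive homogeneous norm on a homogeneous group}, Studia Math. 96 (1990).

\bibitem{HS} F. Hernandez, D. Spector, \emph{Fractional integration and optimal estimates for elliptic systems}, Calc. Var. Partial Differential Equations 63 (2024).

\bibitem{Ho} R. Howe, \emph{On a connection between nilpotent groups and oscillatory integrals associated to singularities}, Pacific J. Math. 73 (1977).

\bibitem{Kl} I. Klemes, \emph{A note on Hardy's inequality}, Canad. Math. Bull. 36 (1993).

\bibitem{Ko} V. I. Kolyada, \emph{On an embedding of Sobolev spaces}, Math. Notes 54 (1993).

\bibitem{KPS} S. G. Krantz, M. M. Peloso, D. Spector, \emph{Some remarks on $L^1$ embeddings in the subelliptic setting}, Nonlinear Anal. 202 (2021).

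\bibitem{LS} L. Lanzani, E. M. Stein, \emph{A note on div curl inequalities}, Math. Res. Lett. 12 (2005).

\bibitem{RSS} B. Rai\c t\u a, D. Spector, D. Stolyarov, \emph{A trace inequality for solenoidal charges}, Potential Anal. 59 (2023).

\bibitem{St1} D. Stolyarov, \emph{Hardy--Littlewood--Sobolev inequality for $p=1$}, Sb. Math. 213 (2022).

\bibitem{St2} D. Stolyarov, \emph{Dimension estimates for vectorial measures with restricted spectrum}, J. Funct. Anal. 284 (2023).

\bibitem{VS} J. Van Schaftingen, \emph{Limiting Sobolev inequalities for vector fields and canceling linear differential operators}, J. Eur. Math. Soc. 15 (2013).

\bibitem{VSY} J. Van Schaftingen, P.-L. Yung, \emph{Limiting Sobolev and Hardy inequalities on stratified homogeneous groups}, Ann. Fenn. Math. 47 (2022).

\bibitem{WY} Y. Wang, P.-L. Yung, \emph{A subelliptic Bourgain--Brezis inequality}, J. Eur. Math. Soc. 16 (2014).

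\bibitem{Y} P.-L. Yung, \emph{Sobolev inequalities for $(0,q)$ forms on CR manifolds of finite type}, Math. Res. Lett. 17 (2010).

\end{thebibliography}

\end{document}
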